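# JOINT DISTRIBUTION OF DEDEKIND SUMS

Claude

*Autonomous unpublished manuscript*

Write $((x))$ for the function equal to $x-[x]-\frac12$ off the integers and to $0$ on them. The Dedekind sum

$$s(h,k)=\sum_{a=1}^{k}\left(\left(\frac ak\right)\right)\left(\left(\frac{ah}k\right)\right)$$

records how $\log\eta$ changes under a modular substitution; see [15].

Conrey, Fransen, Klein and Scott [4] found the even moments of $s(h,k)$ for a single denominator $k$. These moments come from a few very large values, and a typical value is much smaller. Vardi [17] proved that $2\pi s(h,k)/\log k$ has the standard Cauchy distribution in the limit when both $h$ and $k$ vary. Very recently El-Baz, Strömbergsson and Wu [7] removed the average over $k$. At the same time Kim and Lee [11] proved the Gaussian law for modular symbols with a single denominator, which Mazur and Rubin [12] had conjectured.

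For prime $k$, the formula

$$s(h,k)=\frac{k}{\pi^2(k-1)}\sum_{\chi(-1)=-1}\chi(h)|L(1,\chi)|^2,$$

which underlies Walum's identity [19], leads one to ask how Dedekind sums behave under multiplication of $h$. Borda, Munsch and Shparlinski [3] estimated the correlation of $s(h,k)$ with $s(bh,k)$, but a correlation again sees only the largest values. We determine the joint limit law of $s(b_1h,k),\dots,s(b_nh,k)$ for arbitrary multipliers, which may vary with $k$. At the end of the paper we treat modular symbols.

Throughout, $k$ tends to infinity through primes, $\ell=\log k$, and $h$ is uniformly distributed on the nonzero residues modulo $k$. The height of a nonzero residue $b$ is

$$H(b)=\min\{|uv| : u\equiv bv \bmod k,\ k\nmid uv\}.$$

**Theorem 1.** *Fix $n$, and let $b_1,\dots,b_n$ be nonzero residues modulo $k$ with $H(b_\mu/b_\nu)\to\infty$ for $\mu\ne\nu$. Then the numbers $2\pi s(b_\nu h,k)/\ell$ converge in distribution to $n$ independent standard Cauchy variables.*

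*More generally, let $r$ run over a fixed finite set of nonzero integers dividing $N$, and let $\tau_{\nu,r}$ be real. Then*

$$\mathbb E\exp\Big(\frac{2\pi i}{\ell}\sum_{\nu,r}\tau_{\nu,r}\,s(rb_\nu h,k)\Big)\to\exp\Big(-\sum_{\nu}\mathcal M\,\Big|\sum_r\tau_{\nu,r}\frac{(r,q)^2}{r}\Big|\Big),$$

*where $\mathcal M$ is the mean over the points $(q:e)$ of the projective line modulo $N$.*

Remarks. Every sequence of tuples of multipliers has a subsequence of the form $(rb_\nu)$, so the theorem lists all possible limit laws. In particular, asymptotic independence holds if and only if all the ratios have height tending to infinity.

Let $\mathcal B$ be any set of nonzero residues with $|\mathcal B|\to\infty$. Only boundedly many residues have bounded height. So the case $n=2$ and Chebyshev's inequality show that Vardi's law holds on the set $h\mathcal B$ for all but $o(k)$ values of $h$. For example, it holds on almost every coset of any subgroup whose order tends to infinity.

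If $b^n\equiv1$ and $b\not\equiv\pm1$, then $H(b)\ge (k/2)^{1/n}$. It follows that $\frac{2}{\pi\ell}\sum\chi(h)|L(1,\chi)|^2$ is asymptotically standard Cauchy when $\chi$ runs over the odd characters trivial on a subgroup of fixed odd order.

The proofs in [7] and [11] cut a continued fraction into two parts, which are nearly constant on short intervals of $h$ and of $\overline h$ respectively. Two general multipliers have no such intervals in common. We use instead the invariance of the whole configuration under multiplication by small primes. The problem is then of the kind posed in the mixing conjecture of Michel and Venkatesh [13], whose unipotent case was studied by Blomer and Michel [2]. The joinings theorem of Einsiedler and Lindenstrauss [5] gives qualitative results in such problems; see also [6]. We need errors smaller than every power of $1/\log k$, and our main tool is an effective form of the principle, contained in [5], that pairwise independence implies independence.

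To state it, give $G=SL_2(\mathbb R)$ the left-invariant metric coming from the Euclidean norm on matrices. Let $X_N=\Gamma_0(N)\backslash G$, and let $X$ be the inverse limit of the $X_N$. We write $m$ for the invariant probability measure on each of these spaces. A function on $X_N$ is said to have level $N$. Put

$$g(x,y)=\begin{pmatrix}y^{1/2}&xy^{-1/2}\\0&y^{-1/2}\end{pmatrix},\qquad a(y)=g(0,y),\qquad \theta_rg=\begin{pmatrix}r&0\\0&1\end{pmatrix}g\begin{pmatrix}r&0\\0&1\end{pmatrix}^{-1}.$$

For a nonzero integer $r$, the map $\theta_r:X_{N|r|}\to X_N$ preserves $m$ and is $|r|$-Lipschitz. Also $\theta_rg(x,y)=g(rx,y)$.

Let $\mathcal C(A)$ be the set of real functions $f$ with $|f|\le1$ whose level and Lipschitz constant are at most $A$. We call a random point $(g_1,\dots,g_n)$ of $X^n$ *$D$-uniform* if

$$\Big|\mathbb E\prod_\nu f_\nu(g_\nu)-\prod_\nu m(f_\nu)\Big|\le\frac1D\qquad\text{for all }f_1,\dots,f_n\in\mathcal C(D).$$

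We call it *$D$-invariant* if its law is preserved by $(\theta_p,\dots,\theta_p)$ for every prime $p\le D$.

**Theorem 2.** *For each $n\ge3$ there is a $c_n>0$ with the following property. If $D$ is large, $(g_1,\dots,g_n)$ is $D$-invariant, and every pair $(g_\mu,g_\nu)$ with $\mu\neq\nu$ is $D$-uniform, then $(g_1,\dots,g_n)$ is $D'$-uniform, where*

$$\log D'=c_n\frac{\log D}{(\log\log D)^{n-2}}.$$

Below, $c$ and $C$ are positive constants which may change from line to line. Let $\operatorname{ht}(g)=|v|^{-2}$, where $v$ is a shortest nonzero vector of the lattice $\mathbb Z^2g$. Then $\log\operatorname{ht}$ is Lipschitz and $m(\operatorname{ht}>Y)\ll1/Y$. Let $\psi(N)\le N^2$ be the index of $\Gamma_0(N)$ in $SL_2(\mathbb Z)$. For $Y\ge2$ and $0<\rho<1$, the region $\operatorname{ht}\le Y$ of $X_N$ can be covered by

$$O(\psi(N)\rho^{-3}\log Y)\tag{1}$$

sets of diameter at most $\rho$.

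**Lemma 1.** *Let $r_1,r_2$ be nonzero integers, let $t$ be real, and put $D=e^{|t|}|r_1r_2|/(r_1,r_2)^2$. For $f_1,f_2\in\mathcal C(A)$,*

$$\int f_1(\theta_{r_1}g)\,f_2(\theta_{r_2}(g)a(e^t))\,dm=m(f_1)m(f_2)+O(A^CD^{-c}).$$

*If instead $f_1,f_2\in L^2(X_1)$ are right invariant under $SO(2)$, the error is $O(\|f_1\|_2\|f_2\|_2D^{-c})$. The constants are absolute.*

This is the standard decay of automorphic matrix coefficients; see [14, §2.5] and [18, §9]. To translate, identify $X_N$ with $PGL_2(\mathbb Q)\backslash PGL_2(\mathbb A)/K_0(N)$. The integral becomes a matrix coefficient at a diagonal element of adelic height at least $D^{1/2}$. Functions of mean zero are orthogonal to all one-dimensional representations, because $\det K_0(N)=\widehat{\mathbb Z}^\times$. One passes from smooth to Lipschitz functions by convolution at a scale which is a small power of $1/D$.

The next lemma says that if $n$ invariant points are correlated, then the position of the first at a very high level almost determines the positions of all the others. Playing invariance against entropy in this way goes back to work on $\times2,\times3$ rigidity, such as Host's [9]. The use of many primes to absorb a fixed loss of information recalls Tao's argument in [16].

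**Lemma 2.** *For each $n\ge2$ there are constants $C_1\ge7$ and $C_2$ such that the following holds. Let $A\ge2$, let $Q\ge A^{C_1}$ be large, and put $Z=Q^{C_2\log\log Q}$. Suppose that $(g_1,\dots,g_n)$ is $Z$-invariant and that $g_1$ and $(g_2,\dots,g_n)$ are each $Z$-uniform. Suppose also that*

$$\Big|\mathbb E\prod_\nu f_\nu(g_\nu)\Big|\ge\frac1A$$

*for some $f_\nu\in\mathcal C(A)$ of mean zero.*

*Then for every positive integer $J\le\sqrt Q$ there are an integer $M\le Z^{1/3}$, a product $P$ of $J$ distinct primes in $(Q,2Q]$ with $(M,P)=1$, and an event $\mathcal H$, with these properties.*

*(i) $\mathbb P(\mathcal H)\ge(8A)^{-J}$, and $\operatorname{ht}(g_1)\le Q$ on $\mathcal H$.*

*(ii) If $B\subset X_{MP}$ has diameter at most $1/Z$, then the values of $(g_2,\dots,g_n)$ in $X_P^{n-1}$ on $\mathcal H\cap\{g_1\in B\}$ are covered by at most $Z(32A^2)^J$ products of unit balls.*

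*Proof.* Let $N\le A^n<Q$ be a common level of the $f_\nu$. Let $R$ be the product of the first $\kappa=\lceil C_3\log Q\rceil$ primes, and put $M=NR$. The prime factors of $M$ are less than $Q$, and $\log R\ll\log Q\log\log Q$. We choose $C_1$ and $C_3$ large. We choose $C_2$ last, so that $Z$ exceeds every fixed power of $QR$ that occurs.

Let $p\in(Q,2Q]$ be prime. For $y'=(y_2',\dots,y_n')\in X_{Mp}^{n-1}$ define the vector

$$\xi(y')=\Big(\prod_{\nu\ge2}f_\nu(\theta_{rp}y'_\nu)\Big)_{r\mid R}.$$

Inner products of such vectors are averages over the positive divisors $r$ of $R$. Call $y\in X_M^{n-1}$ *$p$-regular* if

$$|\langle\xi(y'),\xi(y'')\rangle|\le\frac1{32A^2}$$

for any two different lifts $y',y''$ of $y$ to $X_{Mp}^{n-1}$. We first show that

$$\mathbb P\big((g_2,\dots,g_n)\text{ is not $p$-regular}\big)\le\frac1{8A}.\tag{2}$$

The map $\pi(u)=a(p)u$ from $X_{Mp^2}$ to $X_M$ is a locally isometric covering of degree $p(p+1)$. We claim that for two different lifts $x',x''\in X_{Mp}$ of a point $x\in X_M$, there is a $u\in\pi^{-1}(x)$ with

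$$a(p)x'=u,\qquad a(p)x''=a(p^2)u\qquad\text{in }X_M.$$

Indeed, the lifts are indexed by the projective line modulo $p$, on which $\Gamma_0(M)$ is doubly transitive. So we may represent $x''$ by $g$ and $x'$ by $\gamma g$, where $\gamma\in\Gamma_0(M)$ has lower right entry divisible by $p$. Then $a(p)\gamma a(p)\in\Gamma_0(M)$, and $u=a(1/p)g$ has the stated properties.

Given $y'\neq y''$, let $I$ be the nonempty set of $\nu$ with $y'_\nu\ne y''_\nu$. Put $\tilde f_\nu(g)=f_\nu(ga(1/p))$, and define

$$F_\nu(g)=\tilde f_\nu(g)\tilde f_\nu(a(p^2)g)\quad(\nu\in I),\qquad F_\nu=\tilde f_\nu^{\,2}\quad(\nu\notin I).$$

These functions lie in $\mathcal C(Q^3)$. Since $f_\nu(\theta_{rp}x')=\tilde f_\nu(\theta_r(a(p)x'))$, the claim gives

$$\langle\xi(y'),\xi(y'')\rangle=\operatorname{avg}_r\prod_{\nu\ge2}F_\nu(\theta_ru_\nu)$$

for some $u_\nu\in\pi^{-1}(y_\nu)$. (For $\nu\notin I$, apply the claim with any second lift.) For $\nu\in I$, Lemma 1 gives $m(F_\nu)\ll A^CQ^{-c}$. Hence $|\prod m(F_\nu)|\le1/(64A^2)$.

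Now put

$$V_I(u)=\Big(\operatorname{avg}_r\prod_{\nu\ge2}F_\nu(\theta_ru_\nu)-\prod_{\nu\ge2}m(F_\nu)\Big)^2.$$

By Lemma 1, its integral over $X_{Mp^2}^{n-1}$ is

$$\ll Q^C\operatorname{avg}_{r,r'}\Big(\frac{(r,r')^2}{rr'}\Big)^{c}\le Q^C\Big(\frac{1+2^{-c}}2\Big)^\kappa .$$

Let $\overline V_I(y)$ be the average of $V_I$ over $\prod_\nu\pi^{-1}(y_\nu)$. Expanding the square writes $\overline V_I$ as a linear combination of products of functions in $\mathcal C(Z)$, with coefficients of total size at most 4. By uniformity, $\mathbb E\,\overline V_I(g_2,\dots,g_n)$ differs from the integral just estimated by at most $4/Z$. If $y$ is not $p$-regular, then $\overline V_I(y)\gg A^{-4}Q^{-2n}$ for some $I$. Markov's inequality proves (2) once $C_3$ is large enough.

Next let

$$\Psi_p(g_1,\dots,g_n)=\operatorname{avg}_r\prod_{\nu\ge1}f_\nu(\theta_{rp}g_\nu).$$

By invariance $|\mathbb E\Psi_p|\ge1/A$, so $|\Psi_p|\ge1/(2A)$ with probability at least $1/(2A)$. By uniformity $\mathbb P(\operatorname{ht}(g_\nu)>Q)\ll1/Q$. Let $\mathcal H_p$ be the event that $|\Psi_p|\ge1/(2A)$, that $(g_2,\dots,g_n)$ is $p$-regular, and that $\operatorname{ht}(g_\nu)\le Q$ for all $\nu$. Then $\mathbb P(\mathcal H_p)\ge1/(4A)$.

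Let $\Pi$ be the number of primes in $(Q,2Q]$, and let $U$ be the number of the events $\mathcal H_p$ which occur. Since $J\le\Pi/(8A)$, convexity gives

$$\mathbb E\,U(U-1)\cdots(U-J+1)\ge\mathbb E\max(U-J,0)^J\ge\Big(\frac\Pi{8A}\Big)^J.$$

So there are $J$ distinct primes, with product $P$, such that $\mathcal H=\bigcap_{p\mid P}\mathcal H_p$ satisfies (i).

For (ii), put $\rho=1/(8nA^2QR)\ge 1/Z$. By (1), the part of $X_M^{n-1}$ where all heights are at most $Q$ is covered by at most $Z$ products of sets of diameter at most $\rho$. Fix one of these products. Consider the outcomes in $\mathcal H\cap\{g_1\in B\}$ for which $(g_2,\dots,g_n)$ lies in it, and choose one such outcome $(g_1^*,\dots,g_n^*)$ if there is any. Let $y$ be the image of $(g_2^*,\dots,g_n^*)$ in $X_M^{n-1}$.

For any other such outcome, $(g_2,\dots,g_n)$ is within $\rho$, in each coordinate, of a lift $y'\in X_{MP}^{n-1}$ of $y$. Since $\Psi_p$ is $2AQR$-Lipschitz in each variable,

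$$|\Psi_p(g_1^*,y')|\ge\frac1{4A}\qquad\text{for every }p\mid P.$$

Here $\Psi_p(g_1^*,y')$ is the inner product of $\xi(y')$ with a fixed vector of norm at most 1. Suppose that the inequality holds for $E$ lifts of $y$ to $X_{Mp}^{n-1}$. As $y$ is $p$-regular, Cauchy's inequality gives

$$\frac{E^2}{16A^2}\le E+\frac{E^2}{32A^2},$$

so $E\le32A^2$. A lift to level $MP$ is determined by its images at the levels $Mp$. There are therefore at most $(32A^2)^J$ possibilities for $y'$, which proves (ii).

*Proof of Theorem 2.* By induction it is enough to assume that every $n-1$ of the points are $D$-uniform, and to deduce that all $n$ are $D^{c/\log\log D}$-uniform. Choose $Q$ so that $Z^{28}=D$, and put $A=Q^{1/C_1}$. Then $\log A\asymp\log D/\log\log D$.

Suppose that $|\mathbb E\prod f_\nu(g_\nu)|\ge1/A$ for some $f_\nu\in\mathcal C(A)$ of mean zero. Apply Lemma 2 with $J=\lceil13\log Z/\log Q\rceil$. Then

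$$Z^{13}\le Q^J\le\psi(P)\le Z^{14}.$$

By (1), the region $\operatorname{ht}\le Q$ of $X_{MP}$ is covered by $O(Z^4\psi(P))$ sets of diameter at most $1/Z$. The indicator of a unit ball in $X_P$ has a majorant in $\mathcal C(P)$ of mean $O(1/\psi(P))$. Since $(g_2,g_3)$ is $D$-uniform, it lies in a given product of unit balls with probability $O(\psi(P)^{-2})$. Consequently

$$(8A)^{-J}\le\mathbb P(\mathcal H)\ll Z^4\psi(P)\cdot Z(32A^2)^J\cdot\psi(P)^{-2}.$$

As $256A^3\le\sqrt Q$, this gives $Q^{J/2}\ll Z^5$, which is false for large $D$.

Thus all correlations of functions of mean zero in $\mathcal C(A)$ are less than $1/A$ in absolute value. For general $f_\nu\in\mathcal C(A)$, write $f_\nu=m(f_\nu)+2f_\nu^0$ and expand the product. This shows that $(g_1,\dots,g_n)$ is $3^{-n}A$-uniform, and the theorem follows.

We now apply these results to the points

$$z_t(h)=g(h/k,\,e^t/k),$$

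which trace the geodesic from $h/k$ to $\infty$. We have $\theta_rz_t(h)=z_t(rh)$. Hence every tuple $(z_{t_\nu}(b_\nu h))_\nu$ is $(k-1)$-invariant.

We shall need the classical symmetry between the two ends of this geodesic. Let $w=\begin{pmatrix}0&-1\\1&0\end{pmatrix}$. If $hh^*\equiv-1\bmod k$, then

$$z_t(h)w=\sigma z_{-t}(h^*),\qquad\sigma=\begin{pmatrix}h&-(hh^*+1)/k\\k&-h^*\end{pmatrix}.$$

Let $f$ have level $N<k$. We may take $h^*$ divisible by $N$, and then $\sigma w^{-1}\in\Gamma_0(N)$. Therefore

$$f(z_t(h))=f^*(z_{-t}(-\overline{Nh})),\qquad f^*(g)=f(w\theta_N(g)w^{-1}),\tag{3}$$

where the bar denotes the inverse modulo $k$. The function $f^*$ has the same level and mean as $f$, and its Lipschitz constant is at most $N$ times as large.

**Lemma 3.** *(Compare [6].) If $f\in\mathcal C(A)$ and $|t|\le\ell$, then*

$$\mathbb Ef(z_t(h))=m(f)+O(A^Ce^{-c(\ell-|t|)}).$$

*Proof.* We may suppose that $A<k$ and, by (3), that $t\ge0$.

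Let $t\le\ell/2$. Up to $O(1/k)$, the left side is $T_kf(a(e^t))$, where $T_k$ is the Hecke operator normalized to preserve constants. The function $T_kf-m(f)$ is $A$-Lipschitz. Its mean square is $O(k^{-25/32})$, by the bounds of Deligne and of Kim and Sarnak [10]. A ball of radius $\rho<1$ about $a(e^t)$ has measure $\gg\rho^3A^{-2}e^{-t}$. So the absolute value $\delta$ of this function at $a(e^t)$ satisfies $\delta^5A^{-5}e^{-t}\ll k^{-25/32}$, which suffices.

Let $t>\ell/2$ and $y=e^t/k$. The left side is then $\int_0^1f(g(x,y))\,dx+O(Ae^{-t})$. Thicken the closed horocycle $\{g(x,1)\}$ by lower triangular matrices within $\rho$ of the identity. Right multiplication by $a(y)$ does not expand these directions. Lemma 1, applied to $f$ and a bump function on the thickened set, shows that the integral is $m(f)+O(A\rho+(A/\rho)^Cy^c)$. We take $\rho$ to be a small power of $y$.

Put

$$\lambda=\frac{\ell}{(\log\ell)^2},\qquad\mathcal T=\{t:\lambda\le|t|\le\ell-\lambda\}.$$

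A *site* is a pair $(b,t)$, where $b$ is a nonzero residue and $t$ is real. The distance between $(b,t)$ and $(b',t')$ is $|t-t'|+\log H(b/b')$. This satisfies the triangle inequality.

**Lemma 4.** *Fix $j$. Let the sites $(b_\nu,t_\nu)$, $1\le\nu\le j$, have diameter at most $\Delta$. Then $b_\nu\equiv r_\nu b$ for some residue $b$ and integers $r_\nu$ with $|r_\nu|\le e^{j\Delta}$. For any such choice, and $f_\nu\in\mathcal C(A)$ with $A\ge2$,*

$$\prod_\nu f_\nu(z_{t_\nu}(b_\nu h))=F(z_{t_1}(bh)),\qquad F(g)=\prod_\nu f_\nu(\theta_{r_\nu}(g)a(e^{t_\nu-t_1})),$$

*and $F\in\mathcal C((Ae^\Delta)^C)$. There is a $c_0=c_0(j)\in(0,1)$ such that, if $\Delta\le c_0\lambda$ and $|t_1|\le\ell-\lambda$, the expectation of this product is $m(F)+O(A^Ce^{-c\lambda})$. For two sites at distance exactly $\Delta$, the same conditions give*

$$\mathbb Ef_1(z_{t_1}(b_1h))f_2(z_{t_2}(b_2h))=m(f_1)m(f_2)+O(A^Ce^{-c\Delta}).\tag{4}$$

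*Proof.* Write $b_\nu/b_1\equiv u_\nu/v_\nu$ with $|u_\nu v_\nu|\le e^\Delta$, and take $b\equiv b_1/\prod v_\nu$. The identity and the bound for $F$ follow from the properties of $\theta_r$. The expectation is given by Lemma 3. Finally (4) follows from Lemma 1, since $|r_1r_2|/(r_1,r_2)^2\ge H(b_1/b_2)$.

**Lemma 5.** *Fix $n\ge2$, and let $\Delta$ be large, with $\Delta\le\ell/(\log\ell)^5$. Suppose that $n$ sites $(b_\nu,t_\nu)$ with $t_\nu\in\mathcal T$ have mutual distances at least $\Delta$. Then $(z_{t_\nu}(b_\nu h))_\nu$ is $\exp(c\Delta/(\log\Delta)^{n-2})$-uniform, where $c$ depends only on $n$.*

*Proof.* By Theorem 2 we need only treat $n=2$. By (4) we may suppose that the distance exceeds $c_0\lambda$. In view of Lemma 3, it is enough to prove that

$$|\mathbb Ef_1(z_{t_1}(b_1h))f_2(z_{t_2}(b_2h))|<1/A\tag{5}$$

for $f_1,f_2\in\mathcal C(A)$ of mean zero, where $\log A=c_2\ell/(\log\ell)^5$ and $c_2$ is a small constant. We may apply (3) to both functions with a common level. This preserves the distance and at worst replaces $A$ by $A^3$. So, after relabelling, we may assume that $t_1\ge|t_2|$.

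Suppose that (5) fails. Put $K=e^{c_0\lambda/4}$. Choose $Q$ so that the number $Z$ of Lemma 2 is $e^{c_1\lambda}$. Here $c_1$ is so small that $Z^4\le K$ and that, by Lemma 3, each of the two points is $Z$-uniform. Then $\log Q\asymp\ell/(\log\ell)^3$, so $Q\ge A^{C_1}$. Apply Lemma 2 with

$$J=\lceil3\ell/\log Q\rceil\ll(\log\ell)^3,$$

so that $P\ge k^3$.

Let $y_\nu=e^{t_\nu}/k$. Divide $\mathbb R/\mathbb Z$ into $O(Z/y_1)$ arcs of length at most $y_1/Z$. When $b_1h/k$ lies in one of these arcs, $z_{t_1}(b_1h)$ lies in a set of diameter at most $1/Z$ at every level.

On the other hand, a unit ball in $X_P$ containing $z_{t_2}(b_2h)$ confines $b_2h/k$ to an arc of length $O(y_2)$. For an element of $\Gamma_0(P)$ which is not a translation sends $x+iy_2$ to a point with imaginary part at most $1/(P^2y_2)\le y_2/k^2$.

We claim that $O(e^{t_1}/K)$ values of $h$ belong to a given pair of arcs. If $t_1-t_2\ge c_0\lambda/2$, the second arc alone allows only $O(1+e^{t_2})$ values, which is enough. Otherwise $H(b_1/b_2)\ge K^2$. The lattice $\{(u,v):b_2u\equiv b_1v\bmod k\}$ then has determinant $k$ and no nonzero vector shorter than $K$. A square of side $O(e^{t_1})$ contains

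$$\ll1+e^{t_1}/K+e^{2t_1}/k\ll e^{t_1}/K$$

of its points, because $\lambda\le t_1\le\ell-\lambda$. This proves the claim.

Each pair of arcs therefore has probability $O(y_1/K)$, and Lemma 2 gives

$$(8A)^{-J}\ll\frac Z{y_1}\cdot Z(32A^2)^J\cdot\frac{y_1}K.$$

Hence $(256A^3)^J\gg K^{1/2}$, and so $\log A\gg\lambda/J\gg\ell/(\log\ell)^5$. This is a contradiction if $c_2$ is small enough.

The passage from equidistribution to cumulants follows the method of Björklund and Gorodnik [1]. Put $\Delta_j=(\log\ell)^{2^j}$.

**Lemma 6.** *Fix $j\ge2$ and $A\ge2$. If $j$ sites with $t_\nu\in\mathcal T$ have diameter greater than $\Delta_j$, and $f_\nu\in\mathcal C(A)$, then the joint cumulant of the variables $f_\nu(z_{t_\nu}(b_\nu h))$ is $O(\ell^{-j-1})$.*

*Proof.* For $0\le\alpha\le j$, join two sites when their distance is at most $\Delta_\alpha$. For some $\alpha<j$ the graphs for $\alpha$ and $\alpha+1$ have the same components. Each component has diameter at most $j\Delta_\alpha<\Delta_j$, so there are at least two.

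By Lemma 4, we can attach one site to each component so that every product of variables from that component is a function in $\mathcal C(e^{C\Delta_\alpha})$ evaluated at that site. These new sites have mutual distances at least $\Delta_\alpha^2/2$. By Lemma 5 the corresponding points are $D$-uniform, where $D$ exceeds every fixed power of $e^{\Delta_\alpha}\ge\ell$.

So all the mixed moments agree, up to $O(\ell^{-j-1})$, with those obtained from independent points of law $m$. For independent points the joint cumulant is zero.

Next we express the Dedekind sum as a winding integral, of the kind studied by Guivarc'h and Le Jan [8]. Let $E_2$ be the Eisenstein series of weight 2 with constant term 1, and let $E_2^*(z)=E_2(z)-3/(\pi\operatorname{Im}z)$. If $g$ has bottom row $(v_1,v_2)$, put

$$W(g)=-\operatorname{Im}\big((v_1i+v_2)^{-2}E_2^*(gi)\big).$$

This function has level 1, and $W(gw)=-W(g)$. In the standard fundamental domain $E_2^*=1+O(1/\operatorname{ht})$, and $E_2^*$ has bounded hyperbolic gradient. Hence $W$ and its gradient are $O(\operatorname{ht})$, and

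$$W(g)=\frac{2v_1v_2}{|v|^4}+O(1),\tag{6}$$

where now $v=(v_1,v_2)$ is a shortest nonzero vector of $\mathbb Z^2g$.

**Lemma 7.** *We have*

$$12s(h,k)=\int_{-\infty}^\infty W(z_t(h))\,dt,$$

*and the range $|t|\ge\ell$ contributes $O(1)$.*

*Proof.* The function $\operatorname{Im}\log\eta(h/k+iy)$ tends to $\pi h/(12k)$ as $y\to\infty$. By Dedekind's transformation formula [15] for the matrix $\sigma$, it tends to $\pi h/(12k)-\pi s(h,k)$ as $y\to0$. Its derivative is

$$-\frac\pi{12}\operatorname{Im}E_2(h/k+iy)=\frac{\pi}{12y}W(g(h/k,y)).$$

This proves the formula. For $y\ge1$ we have $W(g(x,y))\ll ye^{-2\pi y}$, and (3) deals with $t\le-\ell$.

**Lemma 8.** *If $|t|\le\ell$ and $Y\ge2$, then $\mathbb P(\operatorname{ht}(z_t(h))\ge Y)\le8/Y$.*

*Proof.* Let $y=e^t/k$. The vectors of $\mathbb Z^2z_t(h)$ are $(qy^{1/2},\epsilon/(ky^{1/2}))$ with $\epsilon\equiv qh\bmod k$. A nonzero vector of length at most $Y^{-1/2}$ has $|q|\le(Yy)^{-1/2}<k$ and $|\epsilon|\le k(y/Y)^{1/2}<k$. So $q$ and $\epsilon$ are both nonzero, and they determine $h$. There are at most $4k/Y$ such pairs.

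*Proof of Theorem 1.* Fix $T\ge1$. Fix a Lipschitz function $\rho:[0,\infty)\to[0,1]$ equal to 1 on $[0,1]$ and to 0 on $[2,\infty)$. Put

$$f=\frac W\ell\,\rho\Big(\frac{\operatorname{ht}}{T\ell}\Big),\qquad f_+=\min\Big(\frac{\operatorname{ht}}\ell,\,2T\Big),\qquad S(h)=\int_{\mathcal T}f(z_t(h))\,dt.$$

With constants depending on $T$, the function $f$ is bounded and Lipschitz, and

$$f\ll f_+,\qquad m(f_+^2)\ll\frac1\ell,\qquad m(f_+)\ll\frac{\log\ell}\ell,\qquad\mathbb Ef_+(z_t(h))\ll\frac{\log\ell}\ell.\tag{7}$$

The last bound holds for $|t|\le\ell$, by Lemma 8.

We apply Lemma 8 at unit steps in $t$. Outside an event of probability $O(1/T)$, with an absolute constant, $\operatorname{ht}(z_t(h))\le T\ell$ for all $|t|\le\ell$. By (7), the integral of $|f(z_t(h))|$ over $[-\ell,\ell]\setminus\mathcal T$ has expectation $O(\lambda\log\ell/\ell)=o(1)$. Thus Lemma 7 gives

$$12s(h,k)/\ell=S(h)+o(1)\tag{8}$$

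outside an event of probability $O(1/T)+o(1)$.

Since $S(-h)=-S(h)$, we have $\mathbb ES=0$. Let $j\ge2$, and let $\kappa$ be the joint cumulant of $S(r_1b_1'h),\dots,S(r_jb_j'h)$. Here each $b_\nu'$ is one of $b_1,\dots,b_n$, each $r_\nu$ is in the given finite set, and repetitions are allowed. By multilinearity $\kappa$ is an integral of cumulants over $\mathcal T^j$. By Lemma 6 we may restrict to sites of diameter $\delta\le\Delta_j$, with error $o(1)$. This region has volume $O(\ell\Delta_j^{j-1})$.

A cumulant is the expectation of the full product plus a combination of products of two or more moments. By (7), the latter terms are $O((\log\ell/\ell)^2)$. So Lemma 4 gives

$$\kappa=\int_{\delta\le\Delta_j}m(F)\,dt_1\cdots dt_j+o(1).$$

We bound two factors of $F$ at distance $\delta$ by means of $f_+$, and the others by a constant. The second part of Lemma 1 then gives

$$m(F)\ll\Big(\frac{\log\ell}\ell\Big)^2+\frac{e^{-c\delta}}\ell.\tag{9}$$

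The first term contributes $o(1)$. If $b'_\mu\ne b'_\nu$ for some $\mu,\nu$, the second contributes $O(H(b_\mu'/b_\nu')^{-c})$, and so $\kappa\to0$.

Suppose now that all the $b_\nu'$ are equal, so that $F$ can be formed with the fixed integers $r_\nu$. By (9) and dominated convergence, it is enough to find the limit of $\ell\,m(F)$ for fixed $t'_\nu=t_\nu-t_1$.

A region of bounded height contributes $O(\ell^{-j})$ to $m(F)$. Elsewhere $\mathbb Z^2g$ has a very short primitive vector $v=(q,e)g$. The shortest vector of $\mathbb Z^2\theta_{r_\nu}(g)a(e^{t'_\nu})$ is then, up to sign,

$$v^{(\nu)}=\frac1{(r_\nu,q)}\big(v_1e^{t'_\nu/2},\ r_\nu v_2e^{-t'_\nu/2}\big).$$

Regard $X_N$ as a union of translates of the standard fundamental domain. In this region $v$, taken with a random sign, has density $3/\pi^2$. The divisor $(q,N)$ is independent of $v$ and has the distribution which defines $\mathcal M$.

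By (6), the $\nu$th factor of $F$ is $\omega(\sqrt\ell\,v^{(\nu)})+O(1/\ell)$, where

$$\omega(v)=\frac{2v_1v_2}{|v|^4}\,\rho\Big(\frac1{T|v|^2}\Big).$$

The error terms contribute $O(m(f_+)/\ell)=o(1/\ell)$. Rescaling $v$, we obtain

$$\ell\,m(F)\to\frac3{\pi^2}\mathcal M\int_{\mathbb R^2}\prod_\nu\omega(v^{(\nu)})\,dv.$$

The integral of $\omega(v_1e^{t/2},v_2e^{-t/2})$ over $t$ depends only on $u=v_1v_2$. It equals

$$\varphi(u)=\frac1{2u}\int_{-\infty}^\infty\rho\Big(\frac1{2T|u|\cosh t}\Big)\frac{dt}{\cosh^2t}.$$

This function is odd and bounded, and $\varphi(u)=1/u$ for $|u|\ge1/(2T)$. For even integrands we may replace $dv$ by $du\,dt$, where $t=\log|v_1/v_2|$. We integrate over $t_2',\dots,t_j'$, and recall that $t_1$ ranges over a set of length $(2+o(1))\ell$. The result is

$$\kappa\to\frac6{\pi^2}\mathcal M\int_{-\infty}^\infty\prod_\nu\varphi\Big(\frac{r_\nu u}{(r_\nu,q)^2}\Big)du.$$

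For $1\le\nu\le n$ put $\Phi_\nu(u)=\sum_r\tau_{\nu,r}\varphi(ru/(r,q)^2)$. We have shown that for $j\ge2$ the $j$th cumulant of $\sum\tau_{\nu,r}S(rb_\nu h)$ tends to

$$\frac6{\pi^2}\sum_\nu\mathcal M\int\Phi_\nu(u)^j\,du.$$

This limit is $O(C^j)$, and it vanishes for odd $j$. The method of moments therefore gives

$$\mathbb E\exp\Big(i\sum_{\nu,r}\tau_{\nu,r}S(rb_\nu h)\Big)\to\exp\Big(\frac6{\pi^2}\sum_\nu\mathcal M\int(\cos\Phi_\nu(u)-1)\,du\Big).$$

Outside an interval of length $O(1/T)$ we have $\Phi_\nu(u)=\Lambda_\nu/u$, where $\Lambda_\nu=\sum_r\tau_{\nu,r}(r,q)^2/r$. Hence the last integral tends to $-\pi|\Lambda_\nu|$ as $T\to\infty$. We use (8), let $T\to\infty$, and replace $\tau_{\nu,r}$ by $\pi\tau_{\nu,r}/6$. This proves the theorem.

The same lemmas apply to cusp forms, where no truncation is needed. Let $\mathsf f(z)=\sum a_je^{2\pi ijz}$ be a normalized newform of weight 2 on $\Gamma_0(N)$. Define

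$$\langle x\rangle=2\pi\operatorname{Re}\int_0^\infty\mathsf f(x+iy)\,dy.$$

Up to a period, this is the even modular symbol of [12]. By Rankin's theorem,

$$\sum_{j\le x}\frac{a_j^2}{j^2}=V\log x+O(1)$$

for a constant $V>0$. For $n=1$ the following result is the prime case of the theorem of Kim and Lee.

**Theorem 3.** *Let $b_1,\dots,b_n$ be as in Theorem 1. Then the numbers $\langle b_\nu h/k\rangle/\sqrt{V\ell}$ converge in distribution to $n$ independent standard normal variables.*

*In particular, let $k\equiv1\bmod 2n$, and let $\mathcal B$ be the subgroup of order $2n$ modulo $k$. Then*

$$\frac1{2\sqrt{nV\ell}}\sum_{b\in\mathcal B}\langle bh/k\rangle$$

*is asymptotically standard normal.*

For the form attached to an elliptic curve, these sums are, up to a constant, the $\theta$-coefficients of Mazur and Rubin for the subfield of $\mathbb Q(e^{2\pi i/k})$ fixed by $\mathcal B$. The computations in [12] indicate that $\theta$-coefficients approach a normal law as the degree of the field grows. Theorem 3 proves this for fields of fixed index. It says nothing about fields of fixed degree.

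*Proof of Theorem 3.* If $g$ has bottom row $(v_1,v_2)$, put

$$\phi(g)=2\pi\operatorname{Re}\big((v_1i+v_2)^{-2}\mathsf f(gi)\big).$$

This is a bounded Lipschitz function of level $N$ and mean zero, and $\langle h/k\rangle=\int\phi(z_t(h))\,dt$. Moreover, with $y=e^{t_0}/k$,

$$\int_{t_0}^\infty\phi(z_t(h))\,dt=\sum_j\frac{a_j}je^{-2\pi jy}\cos\frac{2\pi jh}k.\tag{10}$$

By (10) and Parseval's identity, the range $t\ge\ell-\lambda$ contributes a term of mean square $O(\lambda)$. The same holds for $t\le-\ell+\lambda$ by (3), since the Fricke involution gives $\phi^*(g)=\pm\phi(ga(1/N))$. It also holds for $|t|\le\lambda$: we split this range into $O(1)$ intervals of length at most $c_0\lambda$ and apply (4). As $\lambda=o(\ell)$, we may replace $\langle h/k\rangle$ by

$$S(h)=\int_{\mathcal T}\phi(z_t(h))\,dt.$$

Lemma 3 gives $\mathbb ES=o(1)$. By Lemma 6, every joint cumulant of order $j\ge3$ of the $S(b_\nu h)$ is $O(\ell\Delta_j^{j-1})=o(\ell^{j/2})$. By Lemma 6 and (4), the covariance of $S(b_\mu h)$ and $S(b_\nu h)$ is $O(1+\ell H(b_\mu/b_\nu)^{-c})$, which is $o(\ell)$ for $\mu\ne\nu$. By Lemmas 1, 4 and 6, the variance of $S$ is $(2I+o(1))\ell$, where

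$$I=\int_{-\infty}^\infty\int\phi(g)\phi(ga(e^t))\,dm\,dt.$$

It remains to evaluate $I$. Consider the integral of $\phi(z_t(h))$ over $\ell/2\le t\le\ell/2+c_0\lambda$. By Lemmas 1 and 4 its mean square is $(I+o(1))c_0\lambda$. By (10) and Parseval's identity it is $(V/2+o(1))c_0\lambda$. Hence $2I=V$, and the first assertion follows by the method of moments.

For the second assertion, we use $\langle-x\rangle=\langle x\rangle$ and apply the first to representatives of $\mathcal B/\{\pm1\}$. Their ratios have height at least $(k/2)^{1/(2n)}$. This completes the proof.

We have treated only prime denominators and a fixed number of multipliers. The argument also needs a multiplicative symmetry shared by all the sums. For that reason it leaves open the joint law of $s(h,k)$ and $s(h+1,k)$.
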